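\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\PPP}{\mathrm{PPP}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

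\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[The front of the vector-valued Gaussian free field]{The maximum and the shape of the front of the vector-valued Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the extreme values of the two-dimensional discrete Gaussian free field with values in $\R^d$, $d\ge2$, in a box of side $N$. The maximal norm, recentred by $2\log N+\frac{d-4}{4}\log\log N$, converges to a randomly shifted Gumbel law. The positions, heights, directions and neighbourhoods of all extremal points converge jointly to a Cox process, directed by the critical Liouville measures of the one-dimensional projections of the field. Near its furthest point, the outer envelope of the range of the field has a scaling limit with exponent $3/2$. This limit is the random surface found by Kim and Zeitouni for branching Brownian motion. The main tool is a random rotation of the field, performed scale by scale, which turns its norm into a scalar free field.
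\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ be an integer, let $D=(0,1)^2$, and put $V_N=ND\cap\Z^2$. For a finite set $U\subset\Z^2$, let $G_U$ be $\pi/2$ times the Green function of simple random walk killed on leaving $U$. The discrete Gaussian free field (DGFF) on $U$ is the centred Gaussian field with covariance $G_U$, extended by zero outside $U$. We study the \emph{vector-valued free field} $\h=(h^1,\dots,h^d)$, whose coordinates are independent DGFFs on $V_N$. In the bulk, each coordinate has variance $\log N+O(1)$.

The values $\h(x)$, $x\in V_N$, form a cloud of points in $\R^d$. How far does this cloud reach, and what does it look like there?

Both questions have been answered for branching Brownian motion (BBM) in $\R^d$, the tree-indexed model of $\h$. The last step was taken by Kim and Zeitouni \cite{KZ}, who showed that the cloud ends in thin spikes, of width $L^{3/2}$ at distance $L$ from the tip. That theory relies on the tree, which makes the norms of the particles a branching Bessel process. The norm of the free field has no such structure. As far as we know, even the tightness of its recentred maximum was open for $d\ge2$.

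We answer both questions for the free field. The cloud reaches to distance
\[
m_N(d):=2\log N+\frac{d-4}{4}\log\log N,
\]
and Theorem~\ref{thm:landscape} gives the joint limit of all its points within $O(1)$ of this distance. Theorem~\ref{thm:front} shows that the spikes have the same limiting shape as for BBM.

\subsection{The front of the vector-valued free field}
We write points of $\R^d$ as $p=(p^{(1)},p^{(2)})\in\R\times\R^{d-1}$, and set $\arg p=p/|p|$. For $\theta\in\S^{d-1}\setminus\{-\mathbf e_1\}$, let $\cR_\theta$ be the rotation that takes $\theta$ to $\mathbf e_1$ and fixes the vectors orthogonal to both.

\begin{definition}[Extremal cluster, front]
Let $x^*$ be the maximiser of $|\h|$. The \emph{extremal cluster} is
\[
\cC_N:=\big\{\cR_{\arg\h(x^*)}(\h(y)-\h(x^*)):y\in V_N\big\}.
\]
The \emph{front} of a set $\mathcal P\subset\R^d$ containing the origin is
\[
\ff_{\mathcal P}(s,\vartheta):=\sup\big\{\vartheta\cdot p^{(2)}:p\in\mathcal P,\ p^{(1)}\ge-s\big\},\qquad s\ge0,\ \vartheta\in\S^{d-2}.
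\]
\end{definition}

Thus $\ff_{\cC_N}(s,\vartheta)$ measures how far the cloud extends in the transversal direction $\vartheta$, within depth $s$ of its tip. Let $R$ be a Bessel(3) process started from $0$, and define
\begin{equation}\label{eq:rho}
\rho(s):=\Big(\sup_{\sigma\ge0}\sigma(s-R_\sigma)\Big)^{1/2}.
\end{equation}

\begin{maintheorem}\label{thm:front}
Let $d\ge2$ and $T>0$. As $N\to\infty$ and then $L\to\infty$,
\[
\big(\tfrac12L^{-3/2}\ff_{\cC_N}(sL,\vartheta)\big)_{s\in[0,T],\,\vartheta\in\S^{d-2}}\Rightarrow\big(\rho(s)\big)_{s\in[0,T],\,\vartheta\in\S^{d-2}}
\]
with respect to the supremum norm.
\end{maintheorem}

The iterated limit means that, for each bounded Lipschitz functional, the $\limsup_N$ of the difference of expectations tends to $0$ as $L\to\infty$. The proof is in Section~\ref{sec:front}.

\begin{remark}
The process \eqref{eq:rho} is the one in \cite[Theorem~1]{KZ}. The front there is read off from slabs of unit thickness, whereas we use all points down to depth $s$.
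\end{remark}

\subsection{Extreme value theory of vector-valued fields}
For BBM in $\R^d$, Mallein \cite{Mal} proved that the maximal norm is tight around $\sqrt2t+\frac{d-4}{2\sqrt2}\log t$. Kim, Lubetzky and Zeitouni \cite{KLZ} proved convergence in law. Stasi\'nski, Berestycki and Mallein \cite{SBM} constructed the derivative martingale in almost every direction, and Berestycki, Kim, Lubetzky, Mallein and Zeitouni \cite{BKLMZ} showed that it directs the extremal process. The transversal structure of the clusters was added in \cite{KZ}. Recently Graham, Mytnik and Ryzhik \cite{GMR} showed that the limit of this martingale is nowhere locally bounded on the sphere.

For the scalar DGFF, the first order of the maximum is due to Bolthausen, Deuschel and Giacomin \cite{BDG}. Tightness around $m_N(1)$ is due to Bramson and Zeitouni \cite{BZ}, and convergence in law to Bramson, Ding and Zeitouni \cite{BDZ}. Biskup and Louidor \cite{BL16,BL18,BL20} found the extremal process and its cluster law, and identified the intensity with the critical Liouville measure.

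The maximum of $|\h|$ is the maximum of the Gaussian field $(x,\theta)\mapsto\theta\cdot\h(x)$. This field is logarithmically correlated in $x$ but smooth in $\theta$, so it is not covered by the general theory of Ding, Roy and Zeitouni \cite{DRZ}. Its maximum exceeds that of any fixed projection by an amount of order $\log\log N$.

\subsection{The extremal landscape}
Fix radii $\varrho_N\to\infty$ with $\varrho_N/N\to0$. Call $x$ a \emph{local maximum} of a function if $x$ maximises it over the ball of radius $\varrho_N$ about $x$. The following is the lattice counterpart of the point process introduced in \cite{KZ}.

\begin{definition}
The \emph{extremal landscape} is
\[
\cE_N:=\sum_x\delta\Big(\frac xN,\ |\h(x)|-m_N(d),\ \arg\h(x),\ \cR_{\arg\h(x)}\big(\h(x+\cdot)-\h(x)\big)\Big),
\]
where the sum is over the local maxima of $|\h|$ in $V_N$.
\end{definition}

The last entry lies in $(\R^d)^{\Z^2}$, which carries the product topology. We call the second entry the \emph{height}. Convergence of such point processes means convergence in law of the integrals of bounded continuous functions that vanish below some height.

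Let $\Phi$ be the continuum Dirichlet free field on a square $B$, with covariance $-\log|x-y|+O(1)$, and let $\Phi_\epsilon$ be its circle average. Its critical Liouville measure is
\begin{equation}\label{eq:lqg}
Z^B[\Phi](\d x):=c_*\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\,\epsilon^2e^{2\Phi_\epsilon(x)}\,\d x .
\end{equation}
The limit holds in probability \cite{DRSV,Pow}, and the absolute constant $c_*$ is fixed in (S4) below. Let $\bPhi$ consist of $d$ independent such fields on $D$. Take a jointly measurable version of $Z_\theta:=Z^D[\theta\cdot\bPhi]$, and set
\[
\cZ(\d x,\d\theta):=c_d\,Z_\theta(\d x)\,\d\theta,\qquad c_d:=(2/\pi)^{(d-1)/2},
\]
where $\d\theta$ is surface measure on $\S^{d-1}$.

\begin{maintheorem}\label{thm:landscape}
The total mass $|\cZ|$ is almost surely finite and positive. With $\nu_d$ the law described in Section~\ref{sec:cluster},
\[
\cE_N\Rightarrow\PPP\big(\cZ(\d x,\d\theta)\otimes e^{-2u}\d u\otimes\nu_d\big)\qquad\text{as }N\to\infty,
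\]
where $u$ is the height.
\end{maintheorem}

Theorem~\ref{thm:landscape} is proved in Section~\ref{sec:landscape}. Looking at the highest atom gives the following.

\begin{maincoro}\label{cor:max}
For every $u\in\R$,
\[
\lim_{N\to\infty}\P\Big(\max_{V_N}|\h|\le m_N(d)+u\Big)=\E\exp\big(-\tfrac12e^{-2u}|\cZ|\big).
\]
Moreover, $(x^*/N,\arg\h(x^*))$ converges in law to a sample from $\cZ/|\cZ|$, and the rotated field around $x^*$ converges in law to $\nu_d$.
\end{maincoro}

\begin{remark}
By Le Jan's isomorphism \cite{LJ}, $\frac12|\h|^2$ is the occupation field of the random walk loop soup of intensity $d/2$, in suitable units of time. Corollary~\ref{cor:max} thus gives the limit law of the largest occupation time at all intensities $1,\frac32,2,\dots$. The subcritical thick points of loop soups were studied in \cite{ABJL}. Our method does not treat other intensities.
\end{remark}

\subsection{Description of the limit of the extremal cluster}\label{sec:cluster}
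Let $\fa$ be $\pi/2$ times the potential kernel of $\Z^2$, so that $\fa(0)=0$ and $\fa(z)=\log|z|+O(1)$. The \emph{pinned field} $\phi^0$ is the centred Gaussian field with covariance $\fa(z)+\fa(w)-\fa(z-w)$. The scalar cluster law $\nu$ is the weak limit, as $M\to\infty$, of the law of $\phi^0+2\fa$ conditioned to be nonnegative on $\{|z|\le M\}$ \cite[Theorem~2.3]{BL18}.

Let $\phi\sim\nu$, and let $\psi$ be a vector of $d-1$ independent pinned fields, independent of $\phi$. Then $\nu_d$ is the law of $(-\phi,\psi)$, and the limiting cluster is
\[
\cC:=\{(-\phi(z),\psi(z)):z\in\Z^2\}.
\]

We need a more explicit form of $\nu$. Lemma~\ref{lem:radial} shows that the pinned field splits exactly as
\begin{equation}\label{eq:radial}
\phi^0(z)=W_{\fa(z)}+\chi(z),
\end{equation}
where $W$ is a standard Brownian motion and $\chi$ is an independent centred Gaussian field. For $l>0$, define a law $\P^l$ as follows. The field $\chi$ keeps its law and stays independent of $W$. The process $W$ is a Brownian bridge from $0$ to $0$ on $[0,l]$, and $W_{l+t}=R_t$ for an independent Bessel(3) process $R$. Put
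\[
\phi(z)=2\fa(z)+W_{\fa(z)}+\chi(z),\qquad E_\infty=\{\phi\ge0\text{ on }\Z^2\},\qquad \Q=\int_0^\infty\P^l\,\frac{\d l}{2\pi\sqrt l}.
\]

\begin{proposition}\label{prop:cluster}
We have $0<\Q(E_\infty)<\infty$, and $\nu$ is the law of $\phi$ under $\Q(\,\cdot\mid E_\infty)$. In particular, $\nu(\phi(z)=0)=0$ for $z\ne0$.
\end{proposition}

Formula \eqref{eq:radial} is a lattice version of the splitting of the continuum field into radial and lateral parts \cite{DMS}. It takes the place of the concentric decomposition of \cite{BL18}. The law of $W$ under $\Q$ is the positive half of the penalisation measure of Najnudel, Roynette and Yor \cite{NRY}.

\subsection{Outline of the proofs}
The norm of a Brownian motion $\mathbf B$ in $\R^d$ is a scalar Brownian motion plus $\frac{d-1}2\int\d s/|\mathbf B_s|$. Along a path of speed $2$, this integral grows like $\frac{d-1}4\log t$. At $t=\log N$, that is the difference between $m_N(d)$ and $m_N(1)$.

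For a field, the radial increments at different sites are taken in different directions, and they do not add up to a free field. We repair this by using one direction per box. We reveal $\h$ on finer and finer grids. In each box we project the next increment on the direction of the current field at the centre of the box. By isotropy, these projections add up to \emph{exactly} a scalar DGFF.

It remains to show that at extremal points the norm equals this scalar field plus the Bessel correction. We switch from the norm to the scalar field one block of scales at a time. In a block starting at generation $i$, the scalar tail bound controls all finer scales, uniformly in $N$. A first moment estimate then loses only a factor $e^{Ci^{1/20}}$, while errors have probability $e^{-ci^{3/20}}$. No second moment estimate for the vector field is needed. The intensity $\cZ$ is identified by Fatou's lemma in one direction and Jensen's inequality in the other.

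For Theorem~\ref{thm:front} we follow the geometric picture of \cite{KZ}. The annulus $\{\fa\approx k\}$ contributes to $\cC$ a ball of radius $2k$, centred at depth $2k+W_k$. Optimising its width at depth $sL$ over $k=\sigma L^2$ gives \eqref{eq:rho}.

\subsection{Notation}
We write $n=\log N$ and $m_N=m_N(d)$. The constants $c,C>0$ depend only on $d$ and may change from line to line. The symbols $O_\P$ and $o_\P$ denote bounds in probability. The projection onto $\theta^\perp$ is $P_\theta^\perp$.

\section{Distributional limit of the extremal landscape}\label{sec:landscape}

\subsection{Preliminaries and previous results}
We use the following facts about the scalar DGFF $h$ on $V_N$, rewritten in our normalisation.

\begin{itemize}
\item[(S1)] \cite[Lemma~3.8]{BDZ} For $A\subset V_N$ and $u\in\R$,
\[
\P\big(\max\nolimits_Ah\ge m_N(1)+u\big)\le C(|A|/N^2)^{1/2}(1+u_+)e^{-2u}.
\]
\item[(S2)] \cite{BZ,Ding} For $0\le u\le n^{2/3}$, we have $\P(\max h\le m_N(1)-u)\le Ce^{-cu}$.
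\item[(S3)] \cite[Theorem~1.1]{DZ} For each $K$,
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\P\big(\exists x,y:\ M\le|x-y|\le N/M,\ h(x)\wedge h(y)\ge m_N(1)-K\big)=0.
\]
\item[(S4)] \cite{BL18,BL20} Let $B$ be a square, and let $h^B$ be the DGFF on a lattice rectangle whose corners are within $O(1)$ of those of $NB$. Summing over local maxima,
\[
\sum_x\delta\big(x/N,\ h^B(x)-m_N(1),\ h^B(x)-h^B(x+\cdot)\big)\Rightarrow\PPP(Z^B\otimes e^{-2u}\d u\otimes\nu).
\]
For a suitable $c_*$, the measure $Z^B$ has the law of \eqref{eq:lqg}. It is almost surely finite and positive, and gives no mass to a given Lebesgue-null set.
\end{itemize}

Bounds (S1) and (S3) pass to subdomains, at the cost of a constant factor, by the Gibbs--Markov property. We apply them to rectangles whose sides differ by $O(1)$. We also use the identity
\begin{equation}\label{eq:green}
G_U(y,x)=\mathrm E_y\,\fa(S_{\tau_U}-x)-\fa(y-x),
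\end{equation}
where $S$ is simple random walk and $\tau_U$ is its exit time from $U$.

\begin{lemma}\label{lem:harmonic}
Let $g$ be a centred Gaussian field which is harmonic, with variance at most $v$, on the ball of radius $\varrho$ about $x$. With probability at least $1-Ce^{-c\lambda^2}$, all $y$ with $|y-x|\le\varrho/2$ satisfy
\[
|g(y)|\le\lambda\sqrt v\qquad\text{and}\qquad|g(y)-g(x)|\le\lambda\sqrt v\,|y-x|/\varrho .
\]
\end{lemma}
\begin{proof}
By the interior estimates for discrete harmonic functions \cite[Section~6.3]{LL}, $|g|$ and $\varrho|\nabla g|$ are bounded on the inner ball by $C$ times the average of $|g|$ over the whole ball. By Jensen's inequality, this average $\bar g$ satisfies $\E e^{\bar g^2/4v}\le\sqrt2$.
\end{proof}

\subsection{The rotated field}
Define $J$ by $(J+1)^2\log2\le n<(J+2)^2\log2$. For $1\le j\le J$, put
\[
t_j=j^2\log2,\qquad\ell_j=Ne^{-t_j},\qquad\delta_j=\exp(-j^{1/20}).
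\]
Let $\Gamma_j$ be the union of the horizontal and vertical lattice lines at coordinates $\lfloor k\ell_j\rfloor$, $k\in\Z$. These grids increase with $j$. The components of $V_N\setminus\Gamma_j$ are the \emph{boxes of generation $j$}. Write $[x]_j$ for a fixed central site of the box containing $x$. The \emph{regular} points are
\[
\Reg_j:=\{x\in V_N:\ \dist(x,\Gamma_j)\ge\delta_j\ell_j,\ \dist(x,\partial V_N)\ge\delta_jN\}.
\]
Since $\ell_J\ge2^{2J+1}$, we have $|V_N\setminus\Reg_j|\le C\delta_jN^2$.

Let $\cF_j=\sigma(\h|_{\Gamma_j})$ and $\h_j=\E[\h\mid\cF_j]$. This is the harmonic extension of $\h$ from $\Gamma_j$. For the last generation, set
\[
t_{J+1}=n,\qquad\h_{J+1}=\h,\qquad\cF_{J+1}=\sigma(\h),\qquad\Reg_{J+1}=V_N.
\]
Then $t_{j+1}-t_j\asymp j$ for all $j\le J$. Define
\[
\bxi_j=\h_{j+1}-\h_j,\qquad\theta_j(x)=\arg\h_j([x]_j),\qquad\zeta_j=\theta_j\cdot\bxi_j,\qquad\eta_j=\sum_{k=j}^J\zeta_k,
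\]
with $\zeta_j=0$ on $\Gamma_j$ and $\eta_{J+1}=0$.

\begin{lemma}\label{lem:gauge}
The field $\eta_j$ is independent of $\cF_j$, and is a scalar DGFF on $V_N\setminus\Gamma_j$. Hence $\theta\cdot\h_j+\eta_j$ is a scalar DGFF on $V_N$ for every fixed $\theta\in\S^{d-1}$.
\end{lemma}
\begin{proof}
By the Gibbs--Markov property, the restrictions of $\bxi_k$ to the boxes of generation $k$ are independent of each other and of $\cF_k$. Each has i.i.d.\ Gaussian coordinates. The direction $\theta_k$ is $\cF_k$-measurable and constant on each box. So $\zeta_k$ is independent of $\cF_k$ and has the law of the first coordinate $\xi_k^1$. It is also $\cF_{k+1}$-measurable. Therefore $(\zeta_j,\dots,\zeta_J)$ is independent of $\cF_j$ and has the law of $(\xi_j^1,\dots,\xi_J^1)$, whose sum is $h^1-h^1_j$.
\end{proof}

We interpolate between a scalar field and $|\h|$ by setting
\[
H_j:=|\h_j|+\eta_j+\tfrac{d-1}4\log(n/t_j).
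\]
Then $H_{J+1}=|\h|$, and
\begin{equation}\label{eq:centering}
H_j-m_N=|\h_j|+\eta_j-m_N(1)-\tfrac{d-1}4\log t_j .
\end{equation}
The next result is the main estimate of the paper. It is proved in Section~\ref{sec:comparison}.

\begin{proposition}\label{prop:comparison}
There is $r_0$ such that the following holds with probability at least $1-Ce^{-cr^{1/20}}$ whenever $r_0\le r\le J$. Suppose that, for $k=r$ or for $k=J+1$, we have $x\in\Reg_k$ and $H_k(x)\ge m_N-r^{1/40}+1$. Then:
\begin{enumerate}
\item[(a)] $x\in\Reg_r\cap\Reg_J$;
\item[(b)] $\big||\h(x)|-H_r(x)\big|\le7r^{-1/4}$ and $|\arg\h(x)-\arg\h_r(x)|\le7r^{-1/4}$;
\item[(c)] $\big||\h_r(x)|-2t_r\big|\le r^{3/2}$ and $|\h_r(x)-\h_r([x]_r)|\le r^{1/5}$;
\item[(d)] $|\h(x)|-\theta_J(x)\cdot\h(x)\le2J^{-1/4}$.
\end{enumerate}
\end{proposition}

For fixed $r$, the extremes of $H_r$ are given by the scalar theory. Write $\bPhi=\bPhi_r+\sum_B\bPhi^B$ for the Gibbs--Markov decomposition along the dyadic squares $B$ of side $e^{-t_r}$. Let $D_r\subset D$ be the limit of $\Reg_r/N$. As $N\to\infty$, the field $\h_r(\lfloor N\cdot\rfloor)$ converges in law to $\bPhi_r$, uniformly on $D_r$. This follows from convergence of the Green functions and Lemma~\ref{lem:harmonic}.

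Let $\hat Z_r$ be a sum of independent copies of the measures $Z^B$, independent of $\bPhi$, and define
\[
\cZ_r(\d x,\d\theta):=t_r^{-(d-1)/2}\,\one_{D_r}(x)\,e^{2|\bPhi_r(x)|}\,\hat Z_r(\d x)\,\delta_{\arg\bPhi_r(x)}(\d\theta).
\]
Apply (S4) in each box, and use Lemma~\ref{lem:gauge} and \eqref{eq:centering}. Summing over the local maxima of $\eta_r$ in $\Reg_r$, we obtain
\begin{equation}\label{eq:hybrid}
\sum_x\delta\Big(\frac xN,\,H_r(x)-m_N,\,\arg\h_r(x),\,\eta_r(x)-\eta_r(x+\cdot)\Big)\Rightarrow\PPP(\cZ_r\otimes e^{-2u}\d u\otimes\nu),
\end{equation}
jointly with the convergence of $\h_r$.

\begin{proposition}\label{prop:intensity}
The masses $|\cZ_r|$ are tight, and $\E e^{-\cZ_r(f)}\to\E e^{-\cZ(f)}$ as $r\to\infty$ for every continuous $f\ge0$ on $\bar D\times\S^{d-1}$. In particular, $|\cZ|<\infty$ almost surely.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:landscape}}\label{sec:pf-landscape}
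Positivity of $|\cZ|$ follows from that of each $Z_\theta(D)$. Fix $K>0$ and take $r$ large. We work on the event of Proposition~\ref{prop:comparison}, intersected with $\{\max|\h|\le n^2\}$. The latter has probability tending to one, by a union bound. Below, $o(1)$ refers to $N\to\infty$ with $r$ fixed. Call $x$ \emph{high} if $|\h(x)|\ge m_N-K-2$.

\emph{Step 1: the field near a high point.}
A high point $x$ lies in $\Reg_J$. So for $j\le J$, the field $\h_j$ is harmonic within distance $2^J$ of $x$, and it is bounded by $n^2$. Its gradient near $x$ is therefore at most $Cn^22^{-J}$. For bounded $z$ this gives
\begin{equation}\label{eq:local}
\begin{aligned}
\h(x+z)-\h(x)&=\bxi_J(x+z)-\bxi_J(x)+o(1),\\
\eta_r(x+z)-\eta_r(x)&=\theta_J(x)\cdot(\h(x+z)-\h(x))+o(1).
\end{aligned}
\end{equation}
By (d), we also have $|\h(x)|=\theta_J(x)\cdot\h(x)+o(1)$ and $\arg\h(x)=\theta_J(x)+o(1)$.

\emph{Step 2: the local maxima agree.}
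By (b), high points satisfy $\eta_r\ge m_N(1)-K'$, where $K'=K+3+\max_{\Reg_r}|\h_r|$ is tight in $N$. Apply (S3) in each box of generation $r$. Outside an event of arbitrarily small probability, there is a constant $M$ such that two points of a box with $\eta_r\ge m_N(1)-K'$ are at distance at most $M$ or at least $N/M$. The high points thus form groups of diameter at most $M$, at mutual distances of order $N$. Within a group, Step 1 gives
\[
|\h(y)|-|\h(x)|=\eta_r(y)-\eta_r(x)+o(1).
\]

Consider a group containing a point with $|\h|\ge m_N-K-1$, and let $x$ maximise $\eta_r$ in it. Suppose that $|y-x|\le\varrho_N$ and $\eta_r(y)>\eta_r(x)$. Then $|y-x|\le M$, and \eqref{eq:local} gives
\[
|\h(y)|\ge\theta_J(x)\cdot\h(y)\ge|\h(x)|-o(1).
\]
So $y$ belongs to the group, a contradiction. Hence $x$ is a local maximum of $\eta_r$.

By \eqref{eq:hybrid} and the last assertion of Proposition~\ref{prop:cluster}, the gap between $\eta_r(x)$ and the other values in the group is bounded away from zero in probability. Therefore $x$ also maximises $|\h|$ in the group, and is a local maximum of $|\h|$. No other member of the group is a local maximum of either field. So the two fields have the same local maxima in $\{|\h|\ge m_N-K-1\}$. By (b), this set contains all atoms of \eqref{eq:hybrid} of height at least $-K$.

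\emph{Step 3: the transversal coordinates.}
Condition on $\cF_J$ and $\zeta_J$, which determine the process \eqref{eq:hybrid}. The fields $P_{\theta_J}^\perp\bxi_J$ on the boxes of generation $J$ are then still independent. Each is the projection of a vector-valued DGFF on its box. The local maxima from Step 2 lie in distinct boxes, at distance at least $2^J$ from the boundaries. By \eqref{eq:green}, the increments of a DGFF around such a point converge to the pinned field.

Together with \eqref{eq:local}, this shows that the fields $\h(x+\cdot)-\h(x)$ at these maxima are, jointly and up to errors vanishing in probability,
\[
-\big(\eta_r(x)-\eta_r(x+\cdot)\big)\theta_J(x)+P^\perp_{\theta_J(x)}\Psi_x .
\]
Here the $\Psi_x$ are independent $d$-component pinned fields, independent of $\cF_J$ and $\zeta_J$.

\emph{Step 4: conclusion.}
Let $\cE_N'$ be $\cE_N$ without the rotation in its last entry. Let $F\ge0$ be bounded and Lipschitz, depend on finitely many sites in that entry, and vanish at heights below $-K$. By (b), replacing $|\h(x)|$ by $H_r(x)$, and $\arg\h(x)$ and $\theta_J(x)$ by $\arg\h_r(x)$, moves these quantities by at most $8r^{-1/4}$. The number of atoms involved and their marks are tight uniformly in $r$, by \eqref{eq:hybrid} and the tightness of $|\cZ_r|$. Steps 2 and 3 therefore give
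\[
\lim_{r\to\infty}\limsup_{N\to\infty}\big|\E e^{-\cE_N'(F)}-\E e^{-\cZ_r(f)}\big|=0,
\]
where
\[
f(x,\theta)=\int e^{-2u}\,\E\big[1-e^{-F(x,u,\theta,-\phi\theta+P_\theta^\perp\Psi)}\big]\,\d u
\]
is continuous. By Proposition~\ref{prop:intensity}, $\E e^{-\cE_N'(F)}\to\E e^{-\cZ(f)}$. This identifies the limit of $\cE_N'$. Finally, $\theta\mapsto\cR_\theta$ is continuous except at one point, which $\cZ$ does not charge, and $\cR_\theta(-\phi\theta+P^\perp_\theta\Psi)$ has law $\nu_d$. \qed

\subsection{Proof of Proposition \ref{prop:intensity}}
Let $r\ge r'\ge r_0$, and apply Proposition~\ref{prop:comparison} at both $r$ and $r'$. Outside an event whose probability is small when $r'$ is large,
\[
\max_{\Reg_r}H_r\le2+\max\big(m_N,\max_{\Reg_{r'}}H_{r'}\big).
\]
For fixed $r'$, the right side minus $m_N$ is tight. By \eqref{eq:hybrid}, $\E[1-\exp(-\frac12e^{-2u}|\cZ_r|)]$ is therefore small for large $u$, uniformly in $r\ge r'$. This proves tightness of $|\cZ_r|$.

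Let $x_B$ be the centre of $B$. Let $T_r$ be the set of $x\in D_r$ such that
\[
\big||\bPhi_r(x)|-2t_r\big|\le r^{3/2}\qquad\text{and}\qquad|\bPhi_r(x)-\bPhi_r(x_B)|\le r^{1/5},
\]
where $B$ is the square containing $x$. By (c), with probability at least $1-Ce^{-cr^{1/20}}$, the limit in \eqref{eq:hybrid} has no atom outside $T_r$ of height above $1-r^{1/40}$. Hence
\begin{equation}\label{eq:atypical}
e^{r^{1/40}}\cZ_r(T_r^c\times\S^{d-1})\to0\quad\text{in probability}.
\end{equation}
Circle averages preserve harmonic functions, and $Z_\theta$ does not charge the grid. So \eqref{eq:lqg} gives
\begin{equation}\label{eq:markov}
Z_\theta=e^{2\theta\cdot\bPhi_r}\sum_BZ^B_\theta,\qquad Z_\theta^B:=Z^B[\theta\cdot\bPhi^B].
\end{equation}

\emph{Upper bound.}
Put $M_r^\theta=e^{2\theta\cdot\bPhi_r}\hat Z_r$ and $f_\theta=f(\cdot,\theta)$. By \eqref{eq:markov}, $M_r^\theta$ and $Z_\theta$ are conditionally i.i.d.\ given $\bPhi_r$. The $\sigma$-fields $\sigma(\bPhi_r)$ increase to $\sigma(\bPhi)$, for which $Z_\theta$ is measurable. Martingale convergence gives
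\[
\E\big(e^{-M_r^\theta(f_\theta)}-e^{-Z_\theta(f_\theta)}\big)^2=2\,\E\Var\big(e^{-Z_\theta(f_\theta)}\mid\bPhi_r\big)\to0 .
\]
Next, $M_r^\theta(D_r^c)$ has the law of $Z_\theta(D_r^c)$. This tends to $0$, because the areas of the sets $D_r^c$ are summable and so $\limsup_rD_r^c$ is a null set. Also $M_r^\theta(D_r\setminus T_r)\le t_r^{(d-1)/2}\cZ_r(T_r^c\times\S^{d-1})$. With \eqref{eq:atypical}, we conclude that
\[
M_r^\theta(f_\theta\one_{T_r})\to Z_\theta(f_\theta)\quad\text{in probability, for each }\theta .
\]

Laplace's method gives $\int e^{2\theta\cdot v}\d\theta\sim(\pi/|v|)^{(d-1)/2}e^{2|v|}$ as $|v|\to\infty$, with the mass concentrating near $\arg v$. Since $|\bPhi_r|\sim2t_r$ on $T_r$,
\[
c_d\int M_r^\theta(f_\theta\one_{T_r})\,\d\theta=\cZ_r(f\one_{T_r})+o(1)|\cZ_r|.
\]
Truncate the integrand at a level $A$, let $r\to\infty$ by bounded convergence, and then let $A\to\infty$. This yields $\limsup_r\E e^{-\cZ_r(f)}\le\E e^{-\cZ(f)}$.

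\emph{Lower bound.}
For a square $B$ that meets $T_r$, put $\theta_B=\arg\bPhi_r(x_B)$. Let $\pi_B$ be the probability measure on the cap $\{|\theta-\theta_B|\le r^{-1/2}\}$ with density proportional to $e^{2(\theta-\theta_B)\cdot\bPhi_r(x_B)}$. Its normalising constant is $(1+o(1))(\pi/2t_r)^{(d-1)/2}$. For $x\in B\cap T_r$ and $\theta$ in the cap, we have uniformly
\[
\theta\cdot\bPhi_r(x)=|\bPhi_r(x)|+(\theta-\theta_B)\cdot\bPhi_r(x_B)+o(1),\qquad|\theta-\arg\bPhi_r(x)|=o(1).
\]
By \eqref{eq:markov}, there is a deterministic sequence $\epsilon_r\to0$ such that
\[
\cZ(f)\ge\sum_B\int Z_\theta^B(g_r)\,\pi_B(\d\theta),\qquad g_r:=\one_{T_r}\,t_r^{-(d-1)/2}e^{2|\bPhi_r|}\big(f(\cdot,\arg\bPhi_r)-\epsilon_r\big)_+ .
\]
Given $\bPhi_r$, the terms of the sum are independent, and the law of $Z_\theta^B$ does not depend on $\theta$. Jensen's inequality in $\pi_B$ gives
\[
\E[e^{-\cZ(f)}\mid\bPhi_r]\le\prod_B\int\E\big[e^{-Z^B_\theta(g_r)}\mid\bPhi_r\big]\pi_B(\d\theta)=\E\big[e^{-\hat Z_r(g_r)}\mid\bPhi_r\big].
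\]
By \eqref{eq:atypical} and tightness, $\hat Z_r(g_r)-\cZ_r(f)\to0$ in probability. Hence $\E e^{-\cZ(f)}\le\liminf_r\E e^{-\cZ_r(f)}$.

Finally, take $f$ constant and let it decrease to $0$. Tightness of $|\cZ_r|$ then shows that $|\cZ|<\infty$. \qed

\section{Proof of Theorem \ref{thm:front}}\label{sec:front}

Theorem~\ref{thm:landscape} reduces the problem to the limiting cluster.

\begin{maintheorem}\label{thm:frontC}
As $L\to\infty$, the process $\frac12L^{-3/2}\ff_\cC(sL,\vartheta)$ converges in law to $\rho(s)$, in the supremum norm on $[0,T]\times\S^{d-2}$.
\end{maintheorem}

\begin{proof}[Proof of Theorem \ref{thm:front}]
Fix $A>0$ and put $\theta^*=\arg\h(x^*)$. Suppose that $\theta^*\cdot\h(y)\ge|\h(x^*)|-A$. Then $|\h(y)|\ge|\h(x^*)|-A$ and $\arg\h(y)=\theta^*+o(1)$. By Steps 1 and 2 of Section~\ref{sec:pf-landscape}, $y$ lies at a tight distance from a local maximum that is at least as high and has direction $\theta^*+o(1)$. The angular marginal of $\cZ$ has no atoms, so distinct atoms of the limit in Theorem~\ref{thm:landscape} have distinct directions. With high probability, this local maximum is therefore $x^*$.

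So the points of $\cC_N$ of depth at most $A$ come from sites at a tight distance from $x^*$. The proof of Theorem~\ref{thm:frontC} shows that $\cC$ has finitely many points of depth at most $A$. By Corollary~\ref{cor:max}, we can couple $\cC_N$ with $\cC$ so that, with probability tending to one,
\[
\ff_\cC(s-1,\vartheta)-1\le\ff_{\cC_N}(s,\vartheta)\le\ff_\cC(s+1,\vartheta)+1\qquad\text{for all }s\le A\text{ and all }\vartheta .
\]
Here we set $\ff_\cC=0$ at negative depths. Take $A=TL$, and use Theorem~\ref{thm:frontC} and the continuity of $\rho$.
\end{proof}

\subsection{Inputs on the lateral field}
Apply \eqref{eq:radial} to each coordinate of $\psi$, writing $\psi=\mathbf W\circ\fa+\bchi$. Then $\X:=(-\chi,\bchi)$ consists of $d$ independent copies of $\chi$. Let $A_k=\{z:k\le\fa(z)<k+1\}$. The following lemma is proved in Section~\ref{sec:scalar}.

\begin{lemma}\label{lem:annulus}
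\begin{enumerate}
\item[(i)] Almost surely there is $C_0<\infty$ such that $|\X(z)|\le2\fa(z)+C_0\log(2+\fa(z))$ for all $z$.
\item[(ii)] For large $k$, $\P(\max_{A_k}\chi<2k-k^{1/10})\le Ce^{-ck^{1/10}}$.
\end{enumerate}
\end{lemma}

Put $R^L_\sigma=R_{\sigma L^2}/L$, which is again a Bessel(3) process. Brownian scaling is a mixing flow, being the shift of a stationary Ornstein--Uhlenbeck process. Hence, for every integrable functional $\Lambda$ and every fixed event $E$,
\begin{equation}\label{eq:mixing}
\E^l[\Lambda(R^L);E]\to\E[\Lambda(R)]\,\P^l(E)\qquad\text{as }L\to\infty .
\end{equation}

\subsection{Proof of Theorem \ref{thm:frontC}}
Let $\rho_L$ be the process \eqref{eq:rho} computed from $R^L$. We show that, for each $l$,
\begin{equation}\label{eq:frontgoal}
\sup_{s\le T,\,\vartheta}\big|\tfrac12L^{-3/2}\ff_\cC(sL,\vartheta)-\rho_L(s)\big|\to0\quad\text{in }\P^l\text{-probability}.
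\end{equation}
This suffices. Indeed, \eqref{eq:mixing} with $E=E_\infty$ then gives the convergence under $\P^l(\,\cdot\mid E_\infty)$, and Proposition~\ref{prop:cluster} lets us integrate over $l$ by dominated convergence. Note that $\sup_{t\le ML^2}|W_t-R_t|=o_\P(L)$ for each $M$.

\emph{Upper bound.}
Suppose that $\phi(z)\le sL$ with $s\le T$. Put $t=\fa(z)$ and $b(t)=C_0\log(2+t)$. Since $\X^{(1)}(z)=2t+W_t-\phi(z)$, Lemma~\ref{lem:annulus}(i) gives
\[
0\le|\X(z)|-\X^{(1)}(z)\le sL-W_t+b(t).
\]
Almost surely $W_t\ge2b(t)$ for large $t$, and the last visit of $W$ to $[0,2TL]$ occurs at a time $O_\P(L^2)$. So $t=O_\P(L^2)$, uniformly over such $z$. It follows that
\[
|\bchi(z)|^2\le2|\X(z)|\big(|\X(z)|-\X^{(1)}(z)\big)\le4t(sL-R_t)+o_\P(L^3)\le4L^3\rho_L(s)^2+o_\P(L^3).
\]
Since $|\mathbf W_t|=O_\P(L)$, this is the upper bound in \eqref{eq:frontgoal}.

\emph{Lower bound.}
Fix $\sigma,u>0$ and $\vartheta\in\S^{d-2}$. Put
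\[
k=\lfloor\sigma L^2\rfloor,\qquad\alpha=uL^{-1/2},\qquad e=(\cos\alpha,\vartheta\sin\alpha).
\]
Let $z$ maximise $e\cdot\X$ over $A_k$. By Lemma~\ref{lem:annulus}, $e\cdot\X(z)=2k+O_\P(k^{1/10})$. The field $P_e^\perp\X$ is independent of $e\cdot\X$, so $|P_e^\perp\X(z)|=O_\P(L)$. The first coordinate of this vector is at most $\sin\alpha$ times its length. Hence
\[
\X^{(1)}(z)=2k-\sigma u^2L+o_\P(L),\qquad\bchi(z)=2\sigma uL^{3/2}\vartheta+O_\P(L).
\]
In terms of the cluster,
\begin{equation}\label{eq:point}
L^{-1}\phi(z)=R^L_\sigma+\sigma u^2+o_\P(1),\qquad\tfrac12L^{-3/2}\psi(z)=\sigma u\,\vartheta+o_\P(1).
\end{equation}

Now $\rho(s)$ is the supremum of $\sigma u$ over the positive rational pairs with $R_\sigma+\sigma u^2<s$, with the convention $\sup\emptyset=0$. Restricting to finitely many pairs gives nondecreasing functions of $s$. As the set of pairs grows, they converge to the continuous function $\rho$, hence uniformly on $[0,T]$. The law of $R^L$ does not depend on $L$. Applying \eqref{eq:point} to a large finite set of pairs and a fine net of directions $\vartheta$ therefore proves the lower bound in \eqref{eq:frontgoal}. \qed

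\section{Estimates on the pinned field and the proof of Proposition \ref{prop:cluster}}\label{sec:scalar}

This section uses only the scalar results (S1) and (S2). We start by justifying \eqref{eq:radial}.

\begin{lemma}\label{lem:radial}
The kernel $\fa(z)\vee\fa(w)-\fa(z-w)$ is positive semidefinite. If $\chi$ has this covariance and $W$ is an independent Brownian motion, then $W\circ\fa+\chi$ is the pinned field.
\end{lemma}
\begin{proof}
The kernel is the covariance of $\phi^0$ minus that of $W\circ\fa$. So we must show that, for finitely supported $\mu$,
\[
v:=\Var\sum_z\mu(z)W_{\fa(z)}\le v^0:=\Var\sum_z\mu(z)\phi^0(z).
\]
The Dirichlet form of $\phi^0$ is $\mathcal D(g)=\frac1{2\pi}\sum_e(\nabla_eg)^2$, where the sum is over edges. Thus $\sum\mu g\le(v^0\mathcal D(g))^{1/2}$ whenever $g(0)=0$ and $g$ is constant outside a finite set.

Let $F(t)=\sum_z\mu(z)(t\wedge\fa(z))$, so that $v=\sum\mu\,(F\circ\fa)=\int_0^\infty F'^2$. Orient each edge so that $\fa(e^-)\le\fa(e^+)$. Summing the Laplacian of $\fa$ over $\{\fa<t\}$ shows that, for every $t>0$,
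\[
\sum_{e:\ \fa(e^-)<t\le\fa(e^+)}\nabla_e\fa=2\pi .
\]
By the Cauchy--Schwarz inequality,
\[
\mathcal D(F\circ\fa)\le\frac1{2\pi}\sum_e\nabla_e\fa\int_{\fa(e^-)}^{\fa(e^+)}F'^2=v .
\]
Taking $g=F\circ\fa$ gives $v\le(v^0v)^{1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:annulus}]
We have $\Var\chi(z)=\fa(z)$ and $|A_k|\le Ce^{2k}$. A union bound gives
\[
\P\big(\max\nolimits_{A_k}|\X|>2k+\lambda\big)\le C(k+\lambda)^de^{-2\lambda},
\]
and (i) follows from the Borel--Cantelli lemma.

For (ii), put $\lambda=k^{1/10}/4$. Choose a lattice square $U$ of side $\ell\in[ce^k,e^k]$ which lies in $A_k$ together with its boundary, and let $z_0$ be its centre. On $U$, write $\phi^0=h^U+g$, where $h^U$ is a DGFF and $g$ is harmonic and independent of $h^U$. Let $z$ maximise $h^U$. By (S2) and (S1), with probability at least $1-Ce^{-c\lambda}$,
\[
h^U(z)\ge2k-\lambda\qquad\text{and}\qquad\dist(z,\partial U)\ge\ell e^{-5\lambda}.
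\]
Now write
\[
\chi(z)=h^U(z)+[g(z)-g(z_0)]+[g(z_0)-W_k]+[W_k-W_{\fa(z)}].
\]
By \eqref{eq:green}, $\Cov(g(y),g(w))=\fa(y)+\fa(w)-\mathrm E_y\fa(S_{\tau_U}-w)$. So, given $h^U$ and on the event above, the first bracket is centred Gaussian with variance at most $C\lambda$. The second has bounded variance, since $\Var g(z_0)=k+O(1)$ and $\Cov(g(z_0),W_k)=\mathrm E_{z_0}[\fa(S_{\tau_U})\wedge k]=k$. The third is bounded by the oscillation of $W$ on $[k,k+1]$. Each bracket is thus at least $-\lambda$ with probability at least $1-Ce^{-c\lambda}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Let $E_m=\{\phi(z)\ge0\text{ whenever }\fa(z)\le m\}$. We first show that
\begin{equation}\label{eq:bridge}
\P^l(E_l)\le C(1+l)^{-3/4}.
\end{equation}
By Lemma~\ref{lem:annulus}(ii) and Gaussian tail bounds, the following two properties hold outside an event of probability $Ce^{-l^c}$. First, $\max_{A_k}(-\chi)\ge2k-k^{1/10}$ for all integers $k\in[l^{1/5},l]$. Second, the bridge oscillates by at most $l^{1/8}$ on every interval of length $l^{1/5}+3$. On $E_l$, the first property gives a time in $[k,k+1)$ at which $W\ge-k^{1/10}-2$, for each such $k\le l-1$. For large $l$, the second then gives $W\ge-3l^{1/8}$ on all of $[0,l]$. A bridge of length $l$ does this with probability $1-\exp(-18l^{-3/4})$, which proves \eqref{eq:bridge}.

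Now let $W$ be a Brownian motion. Its last zero before time $m$ has density $1/(\pi\sqrt{l(m-l)})$. Given that this zero is $l$, the path is a bridge followed by an independent meander with a random sign. By Imhof's relation \cite{Imhof}, a meander of length $s$ is a Bessel(3) process weighted by $\Lambda_s=\sqrt{\pi s/2}/R_s$. Let $F$ be an event depending on finitely many values of $\phi$. For large $m$,
\begin{equation}\label{eq:lastzero}
\sqrt m\,\P(E_m\cap F)=\sum_\pm\int_0^m\E^{l,\pm}[\Lambda_{m-l};E_m\cap F]\,\frac{\d l}{2\pi\sqrt{l(1-l/m)}}.
\end{equation}
Here $\P^{l,+}=\P^l$, and $\P^{l,-}$ is the same law with $W_{l+t}=-R_t$.

The variables $\Lambda_s$ are identically distributed with mean one, and $E_m\downarrow E_\infty$. By \eqref{eq:mixing}, the expectation in \eqref{eq:lastzero} converges to $\P^{l,\pm}(E_\infty\cap F)$. For the minus sign this limit is zero. Indeed, $R_t\ge t^{1/4}$ for large $t$, while $\max_{A_k}(-\chi)\ge2k-k^{1/10}$ for large $k$.

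The event $E_l\supset E_m$ is independent of $R$, so each expectation is at most $\P^l(E_l)$. By \eqref{eq:bridge}, the range $l\ge l_0$ contributes at most $Cl_0^{-1/4}$ to \eqref{eq:lastzero}, uniformly in $m$. Therefore
\[
\sqrt m\,\P(E_m\cap F)\to\Q(E_\infty\cap F),\qquad\Q(E_\infty)<\infty .
\]

For positivity, take $l<\min_{z\ne0}\fa(z)$. Given $\chi$, Lemma~\ref{lem:annulus}(i) shows that $E_\infty$ holds if $R$ is large enough at finitely many positive times and stays above $t^{1/4}$ afterwards. This has positive probability, so $\Q(E_\infty)>0$.

The event that $\phi\ge0$ on $\{|z|\le e^m\}$ lies between $E_{m+C}$ and $E_{m-C}$, so it satisfies the same asymptotics. This identifies $\nu$. The last assertion holds because $W_{\fa(z)}$ has a density under $\P^l$ whenever $z\neq0$ and $l\ne\fa(z)$.
\end{proof}

\section{Proof of Proposition \ref{prop:comparison}}\label{sec:comparison}

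We divide the generations into blocks and treat each block separately. Throughout this section $i$ is large, and $i<i'\le\min(2i,J+1)$. For $i\le j<i'$ we then have $t_j\asymp i^2$ and $t_{j+1}-t_j\asymp i$. Put
\[
\Reg=\bigcap_{j=i}^{i'}\Reg_j,\qquad w_j(x)=\h_j(x)-\h_j([x]_j).
\]
Call $x\in\Reg$ \emph{good} if
\begin{equation}\label{eq:good}
\begin{gathered}
|H_{i'}(x)-H_i(x)|\le i^{-1/4},\qquad|\arg\h_{i'}(x)-\arg\h_i(x)|\le i^{-1/4},\\
\big||\h_j(x)|-2t_j\big|\le i^{3/2}\ \text{ for }j\in\{i,i'\},\qquad|w_i(x)|\le i^{1/5},\\
|\h_{i'}(x)|-\theta_{i'-1}(x)\cdot\h_{i'}(x)\le i^{-1/4}.
\end{gathered}
\end{equation}
Call it \emph{very good} if the same holds with all right-hand sides halved.

\begin{lemma}\label{lem:block}
With probability at least $1-e^{-ci^{1/20}}$, the following holds. If $x\in\Reg_k$ and $H_k(x)\ge m_N-i^{1/40}$, for $k=i$ or for $k=i'$, then $x\in\Reg$ and $x$ is good.
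\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:comparison}]
Apply Lemma~\ref{lem:block} to consecutive terms of the sequence $r,2r,4r,\dots$, stopped at $J+1$. The failure probabilities add up to at most $Ce^{-cr^{1/20}}$. The errors in the first line of \eqref{eq:good} add up to at most $7r^{-1/4}\le1$. Starting from whichever end of the sequence satisfies the hypothesis, induction shows that $x$ is regular and good in every block. This gives (a) and (b). The first block gives (c). The last block, in which $i\ge J/2$, gives (d).
\end{proof}

\subsection{A one-point estimate}
Define the $\cF_{i'}$-measurable fields
\[
Y=|\h_{i'}|,\qquad Y'=|\h_i|+\sum_{j=i}^{i'-1}\zeta_j+\tfrac{d-1}4\log(t_{i'}/t_i),\qquad\bar Y=Y\vee Y'\ge0 .
\]
Then $H_{i'}-H_i=Y-Y'$, so being very good is an $\cF_{i'}$-measurable property. By \eqref{eq:centering},
\begin{equation}\label{eq:Ybar}
(H_i\vee H_{i'})-m_N\le\bar Y+\eta_{i'}-m_N(1).
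\end{equation}

\begin{lemma}\label{lem:onepoint}
For $x\in\Reg$,
\[
\E\big[e^{2\bar Y(x)};\ x\text{ is not very good}\big]\le\exp(2t_{i'}-ci^{3/20}).
\]
\end{lemma}

\begin{proof}
Write $v_j=\h_j(x)$ and $P_j=P^\perp_{\theta_j(x)}$, and omit the argument $x$ from $\theta_j$, $\zeta_j$ and $w_j$.

\emph{Step 1: covariances.}
Let $C_j$ be the covariance of one coordinate of $\h_j$. Put $s_j=C_j(x,x)$ and $q_j=s_{j+1}-s_j$. For $i\le j\le i'\wedge J$, let $B$ be the box of generation $j$ containing $x$. By \eqref{eq:green} and the regularity of $x$, all $y\in B$ satisfy
\begin{equation}\label{eq:cov}
C_j(y,x)=\mathrm E_y\fa(S_{\tau_{V_N}}-x)-\mathrm E_y\fa(S_{\tau_B}-x)=t_j+O(i^{1/20}).
\end{equation}
The same estimate holds for $C_j([x]_j,[x]_j)$. If $i'=J+1$, then also $s_{J+1}=n+O(i^{1/20})$. Consequently
\[
s_j=t_j+O(i^{1/20}),\qquad q_j=t_{j+1}-t_j+O(i^{1/20})\asymp i,\qquad\E|w_j|^2=O(i^{1/20}).
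\]
For $i\le k<j<i'$, the function $C_k(\cdot,x)$ is harmonic within distance $\delta_k\ell_k/2$ of $x$, while $|x-[x]_j|\le4^{-k}\ell_k$. The gradient estimate and \eqref{eq:cov} give $|C_k(x,x)-C_k([x]_j,x)|\le2^{-i}$. Using \eqref{eq:cov} for $k=j$, we obtain
\begin{equation}\label{eq:covsum}
\sum_{k=i}^j|C_k(x,x)-C_k([x]_j,x)|=O(i^{1/20}).
\end{equation}

\emph{Step 2: change of measure.}
Fix $\theta\in\S^{d-1}$. For $i\le j<i'$, choose either $e_j=\theta$ for all $j$ (case I), or $e_j=\theta_j$ for all $j$ (case II). Let $\P^*$ have density
\[
\exp\Big(2\theta\cdot v_i+2\sum_{j=i}^{i'-1}e_j\cdot\bxi_j(x)-2s_{i'}\Big).
\]
Apply the Cameron--Martin formula one generation at a time. Under $\P^*$, the fields
\[
\hat\h_i=\h_i-2\theta\,C_i(\cdot,x),\qquad\hat\bxi_j=\bxi_j-2e_j\,(C_{j+1}-C_j)(\cdot,x)
\]
have the joint law that $\h_i$ and the $\bxi_j$ have under $\P$, and $\hat\bxi_j$ is independent of $\cF_j$. Put $\hat\h_j=\hat\h_i+\sum_{i\le k<j}\hat\bxi_k$. Since $\theta_j$ is $\cF_j$-measurable, the variables $\theta_j\cdot\hat\bxi_j(x)$ are independent $N(0,q_j)$. Likewise, the variables $|P_j\hat\bxi_j(x)|^2/q_j$ are independent and chi-square with $d-1$ degrees of freedom.

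Let $\mathcal T$ be the event that, for all indices of the block,
\begin{gather*}
|\hat\h_j(x)|\le i^{1.1},\qquad|\hat\bxi_j(x)|\le i^{0.6},\qquad|\hat\h_j(x)-\hat\h_j([x]_j)|\le i^{0.1},\\
\Big|\sum_{k=i}^j\theta_k\cdot\hat\bxi_k(x)\Big|\le i^{1.1},\qquad\Big|\sum_{k=i}^{i'-1}\frac{|P_k\hat\bxi_k(x)|^2-(d-1)q_k}{t_k}\Big|\le i^{-0.4}.
\end{gather*}
Here $j\le i'$ in the first condition and $j<i'$ in the others. Gaussian tail bounds apply to the first four conditions. The last sum has at most $i$ independent centred subexponential terms of scale $C/i$, so Bernstein's inequality applies. Altogether,
\[
\P^*(\mathcal T^c)\le Ce^{-ci^{3/20}}.
\]

\emph{Step 3: on $\mathcal T$, the point $x$ is very good.}
By \eqref{eq:covsum}, $|w_j|=O(i^{0.1})$. The triangle inequality gives
\begin{equation}\label{eq:upper}
|v_j|\le2t_j+O(i^{1.1}),\qquad|v_{i'}-v_i|\le2(t_{i'}-t_i)+O(i^{1.1}).
\end{equation}
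In case I, we have $v_j=2s_j\theta+O(i^{1.1})$. In case II, note that $v_j-w_j$ is a positive multiple of $\theta_j$, so
\[
|v_{j+1}|\ge\theta_j\cdot v_{j+1}\ge|v_j|-2|w_j|+2q_j+\theta_j\cdot\hat\bxi_j(x).
\]
We sum this inequality, starting from $|v_i|\ge2s_i-i^{1.1}$. In both cases we find
\begin{equation}\label{eq:radius}
|v_j|=2t_j+O(i^{1.1}),\qquad i\le j\le i'.
\end{equation}
The identity
\[
|v_{i'}-v_i|^2=(|v_{i'}|-|v_i|)^2+|v_i|\,|v_{i'}|\,|\arg v_{i'}-\arg v_i|^2,
\]
combined with \eqref{eq:upper} and \eqref{eq:radius}, gives $|\arg v_{i'}-\arg v_i|=O(i^{-0.45})$.

Next, $P_jv_j=P_jw_j=O(i^{0.1})$. In case I this implies $|P_j\theta|=O(i^{-0.9})$, and in case II we have $P_je_j=0$. In both cases,
\[
P_jv_{j+1}=P_j\hat\bxi_j(x)+O(i^{0.1})=O(i^{0.6}).
\]
Also, $\theta_j\cdot v_j$ and $\theta_j\cdot v_{j+1}$ both equal $2t_j+O(i^{1.1})$. We use the identity
\[
|y|-\theta_j\cdot y=\frac{|P_jy|^2}{|y|+\theta_j\cdot y}.
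\]
For $y=v_{j+1}$ it gives $|v_{j+1}|-\theta_j\cdot v_{j+1}=O(i^{-0.8})$. Subtracting the same identity for $y=v_j$, we get
\[
|v_{j+1}|-|v_j|-\zeta_j=\frac{|P_j\hat\bxi_j(x)|^2}{4t_j}+O(i^{-1.3}).
\]
Sum over $j$, and use the last condition in $\mathcal T$. Since $\sum_jq_j/t_j=\log(t_{i'}/t_i)+O(i^{-0.9})$, the result is $Y(x)-Y'(x)=O(i^{-0.3})$. For large $i$, these estimates show that $x$ is very good.

\emph{Step 4: conclusion.}
For every $v\in\R^d$ we have $e^{2|v|}\le C(1+|v|)^d\int e^{2\theta\cdot v}\d\theta$. Apply this to $v_{i'}$ in $e^{2Y}$, which leads to case I, and to $v_i$ in $e^{2Y'}$, which leads to case II. Under $\P^*$, the $2d$-th moments of $|v_i|$ and $|v_{i'}|$ are at most $i^C$. By the Cauchy--Schwarz inequality, the expectation in the lemma is at most
\[
Ce^{2s_{i'}}\,i^C\sup\P^*(\mathcal T^c)^{1/2},
\]
where the supremum is over $\theta$ and the two cases. Since $s_{i'}=t_{i'}+O(i^{1/20})$, the lemma follows.
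\end{proof}

\subsection{Proof of Lemma \ref{lem: block}}
If $i'\le J$, let $\mathcal S$ be a maximal $\delta_{i'}^2\ell_{i'}$-separated subset of $\Reg$. Assign to each $x\in\Reg$ a nearest point $x'\in\mathcal S$. The points $x$ and $x'$ lie in the same box of generation $i'$, and hence of each earlier generation. If $i'=J+1$, take $\mathcal S=\Reg$ and $x'=x$. In both cases,
\begin{equation}\label{eq:count}
|\mathcal S|\le\exp(2t_{i'}+Ci^{1/20}).
\end{equation}

Let $\Omega$ be the event that $|\h_k|\le i^4$ on $\Reg_k$ for $k\in\{i,i'\}$, and that
\[
|\h_j(x)-\h_j(x')|\le i^{-2}\qquad\text{for all }x\in\Reg\text{ and }i\le j\le i'.
\]
For $j\le k\le i'\wedge J$, the field $\h_j$ is harmonic, with variance at most $Ci^2$, on the ball of radius $\delta_k\ell_k/2$ about any point of $\Reg_k$. We apply Lemma~\ref{lem:harmonic} with $\lambda=i^2$ on at most $e^{Ci^2}$ such balls. For $k=J+1$ we use instead a union bound over the $N^2\le e^{Ci^2}$ sites. This gives $\P(\Omega^c)\le e^{-ci^4}$.

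\emph{Irregular points.}
Let $k\in\{i,i'\}$, and suppose that $x\in\Reg_k\setminus\Reg$ satisfies $H_k(x)\ge m_N-i^{1/40}$. Fix an $i^{-4}$-net of $\S^{d-1}$ with at most $i^C$ points. On $\Omega$, \eqref{eq:centering} shows that some $\theta$ in the net satisfies
\[
\theta\cdot\h_k(x)+\eta_k(x)\ge m_N(1)-i^{1/40}-1 .
\]
By Lemma~\ref{lem:gauge}, the left side is a scalar DGFF on $V_N$. Since $|V_N\setminus\Reg|\le Ci\delta_iN^2$, (S1) bounds the probability that such an $x$ exists by
\[
i^C\delta_i^{1/2}e^{2i^{1/40}}\le e^{-ci^{1/20}}.
\]

\emph{Regular points that are not good.}
Suppose that $x\in\Reg$ is not good and that $(H_i\vee H_{i'})(x)\ge m_N-i^{1/40}$. On $\Omega$, the values of $Y$ and $Y'$ at $x$ and at $x'$ differ by $O(1/i)$. Moreover, $x'$ is not very good, since otherwise $x$ would be good. By \eqref{eq:Ybar},
\begin{equation}\label{eq:fine}
\eta_{i'}(x)\ge m_N(1)-\bar Y(x')-i^{1/40}-1 .
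\end{equation}

Fix $x'\in\mathcal S$ and condition on $\cF_{i'}$. If $i'\le J$, then by Lemma~\ref{lem:gauge}, $\eta_{i'}$ is a DGFF on the box containing $x'$. We have $m_{\ell_{i'}}(1)\le m_N(1)-2t_{i'}+C\log i$. Apply (S1) in this box with
\[
u=2t_{i'}-\bar Y(x')-i^{1/40}-1-C\log i\le2t_{i'}.
\]
The conditional probability that \eqref{eq:fine} holds for some $x$ in the box is then at most
\[
i^C\exp\big(2i^{1/40}+2\bar Y(x')-4t_{i'}\big).
\]
If $i'=J+1$, then $\eta_{i'}=0$ and $n\asymp i^2$, and the same expression bounds the indicator of \eqref{eq:fine}.

Take expectations on the event that $x'$ is not very good, and sum over $x'\in\mathcal S$. By Lemma~\ref{lem:onepoint} and \eqref{eq:count}, the total is at most
\[
i^C\exp\big(2i^{1/40}+Ci^{1/20}-ci^{3/20}\big)\le e^{-i^{1/20}}
\]
for large $i$. This proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{ABJL} E.~A\"id\'ekon, N.~Berestycki, A.~Jego and T.~Lupu. Multiplicative chaos of the Brownian loop soup. \emph{Proc. Lond. Math. Soc.} 126 (2023).

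\bibitem{BKLMZ} J.~Berestycki, Y.~H.~Kim, E.~Lubetzky, B.~Mallein and O.~Zeitouni. The extremal point process of branching Brownian motion in $\R^d$. \emph{Ann. Probab.} 52 (2024).

\bibitem{BL16} M.~Biskup and O.~Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345 (2016).

\bibitem{BL18} M.~Biskup and O.~Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).

\bibitem{BL20} M.~Biskup and O.~Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375 (2020).

\bibitem{BDG} E.~Bolthausen, J.-D.~Deuschel and G.~Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29 (2001).

\bibitem{BDZ} M.~Bramson, J.~Ding and O.~Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69 (2016).

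\bibitem{BZ} M.~Bramson and O.~Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{Ding} J.~Ding. Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).

\bibitem{DRZ} J.~Ding, R.~Roy and O.~Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017).

\bibitem{DZ} J.~Ding and O.~Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42 (2014).

\bibitem{DMS} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).

\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Comm. Math. Phys.} 330 (2014).

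\bibitem{GMR} C.~Graham, L.~Mytnik and L.~Ryzhik. Persistent anisotropy in multi-dimensional branching Brownian motion. arXiv:2608.20537.

\bibitem{Imhof} J.-P.~Imhof. Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications. \emph{J. Appl. Probab.} 21 (1984).

\bibitem{KLZ} Y.~H.~Kim, E.~Lubetzky and O.~Zeitouni. The maximum of branching Brownian motion in $\R^d$. \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{KZ} Y.~H.~Kim and O.~Zeitouni. The shape of the front of multidimensional branching Brownian motion. arXiv:2401.12431.

\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LJ} Y.~Le~Jan. \emph{Markov Paths, Loops and Fields}. Lecture Notes in Mathematics 2026, Springer, 2011.

\bibitem{Mal} B.~Mallein. Maximal displacement of $d$-dimensional branching Brownian motion. \emph{Electron. Commun. Probab.} 20 (2015).

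\bibitem{NRY} J.~Najnudel, B.~Roynette and M.~Yor. \emph{A Global View of Brownian Penalisations}. MSJ Memoirs 19, 2009.

\bibitem{Pow} E.~Powell. Critical Gaussian multiplicative chaos: a review. \emph{Markov Process. Related Fields} 27 (2021).

\bibitem{SBM} R.~Stasi\'nski, J.~Berestycki and B.~Mallein. Derivative martingale of the branching Brownian motion in dimension $d\ge1$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\end{thebibliography}

\end{document}
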